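\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{exam}[subsubsection]{Example}

\newcommand\sss{\subsubsection}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\FF{\mathbb{F}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\Av{\mathrm{Av}}
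\newcommand\cl{\mathrm{cl}}
\newcommand\End{\mathrm{End}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Irr{\mathrm{Irr}}
\newcommand\len{\mathrm{length}}
\newcommand\NS{\mathrm{NS}}
\newcommand\sgn{\mathrm{sgn}}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\WF{\mathrm{WF}}
\newcommand\Wh{\mathrm{Wh}}
\newcommand\bt{\boxtimes}
\newcommand\ov{\overline}
\newcommand\D{\Delta}
\newcommand\G{\Gamma}
\newcommand\Th{\Theta}

\title[Wave front sets of modular representations]{Wave front sets of modular representations of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every simple module of a finite reductive group in good characteristic $p$, with coefficients of any characteristic $\ell\ne p$, has a wave front set: among the unipotent classes for which it has a generalized Whittaker model, one contains all the others in its closure. This is the modular form of a conjecture of Kawanaka. We also show that this class governs the dimension of the module and its extensions with other simple modules.
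\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article concerns a question in the modular representation theory of finite groups of Lie type. We answer it using the microlocal geometry of the flag variety.

On the side of finite groups, Kawanaka \cite{Ka} conjectured that generalized Gelfand--Graev representations attach a single unipotent class to each irreducible complex character. The conjecture is now a theorem, and it underlies much of what is known about decomposition matrices. Our main result (Theorem \ref{th:intro main}) is that the same statement holds for simple modules in every non-defining characteristic $\ell$. There is no condition on $\ell$, on the size of the finite field, on the center of the group or on the block.

On the side of geometry, a module determines a perverse sheaf constructible along the Bruhat cells, and hence an effective Lagrangian cycle. We show that the generalized Whittaker models of the module detect the image of this cycle under the moment map, much as in the work of Schmid and Vilonen \cite{SV} on real groups. The problem is then to prove that this image is irreducible.

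\subsection{Generalized Whittaker models and wave front sets}

\sss{Generalized Gelfand--Graev representations}
Let $G$ be a connected reductive group over $\ov\FF_p$, and let $F$ be the Frobenius map of an $\FF_q$-structure on $G$. Let $k=\ov\FF_\ell$ with $\ell\neq p$. Assume that $p$ is good for $G$. To each unipotent $u\in G^F$, Kawanaka attaches a representation $\G_u$ of $G^F$, induced from a linear character of a $p$-subgroup (see \cite{Ka,Ta}). We regard $\G_u$ as a projective $kG^F$-module. For a finite-dimensional $kG^F$-module $V$ put
\[
\Wh_u(V)=\Hom_{G^F}(\G_u,V).
\]
The \emph{wave front set} $\WF(V)$ is the union of the closures of the $G$-conjugacy classes of those $u$ for which $\Wh_u(V)\ne0$.

\begin{theorem}[See Theorem \ref{th:main} and Proposition \ref{p:WF}]\label{th:intro main}
Let $p$ be good for $G$, and let $L$ be a simple $kG^F$-module. There is a unique $F$-stable unipotent class $\cO_L$ of $G$ such that
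\begin{enumerate}
\item $\Wh_u(L)\ne0$ for some $u\in\cO_L^F$;
\item if $\Wh_u(L)\neq 0$, then $u\in\ov{\cO_L}$.
\end{enumerate}
In other words, $\WF(L)=\ov{\cO_L}$.
\end{theorem}

\sss{Earlier work}
For complex characters, Lusztig \cite{Lu} proved Kawanaka's conjecture when $p$ and $q$ are large. Achar and Aubert \cite{AA} obtained the closure condition (2), and Taylor \cite{Ta} extended both results to good $p$. These proofs use the classification of irreducible characters.

For simple modules in characteristic $\ell$ no such classification is available in general. Theorem \ref{th:intro main} follows formally from the complex case for blocks whose decomposition matrix is unitriangular in the strong sense conjectured by Geck and Hiss \cite[Conjecture 2.1]{Ge}. Unitriangularity theorems are known for general linear and unitary groups (see \cite{Ge}), for unipotent blocks when $\ell$ is very good (Brunat, Dudas and Taylor \cite{BDT}), and for unipotent blocks at certain bad primes (Chaneb \cite{Ch}). Dudas and Malle \cite{DM} study a related numerical invariant of Brauer characters. We know of no earlier result covering all blocks and all $\ell$. Our proof uses neither decomposition matrices nor the classification of characters.

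The theorem is not a formal property of Whittaker models: Tsai \cite{Ts} showed that its analogue for $p$-adic groups is false.

\begin{exam}
Let $G^F=\mathrm{Sp}_4(q)$ with $q$ odd, and let $\ell=2$. The Weil modules of dimension $(q^2-1)/2$ lie in the principal block. Their class $\cO_L$ is the minimal one. It is not special, so it is not attached to any unipotent character.
\end{exam}

\subsection{Characteristic cycles of modular perverse sheaves}

The proof has two steps. The first (Theorem \ref{th:irr}) says that the characteristic cycle of a simple monodromic perverse sheaf on the flag variety, with coefficients in $k$, sweeps out the closure of one nilpotent orbit. In characteristic zero this is the irreducibility theorem for primitive ideals \cite{BB,Jo,KT}. We cannot use enveloping algebras, so we study instead the growth of the length of a sheaf under iterated wall-crossing. The use of the Perron--Frobenius theorem to select a representation of the Weyl group in a cell is due to Kildetoft and Mazorchuk \cite{KM}; see also Lusztig \cite{Lu2} and, for $p$-cells, Jensen \cite{Je}.

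The second step transfers this result to $G^F$ by means of an exact version of the horocycle transform (Theorem \ref{th:exact}). For character sheaves such exactness results are proved in \cite{BFO,CY}. For $G^F$ the exactness is essentially a dual form of the theorem of Eteve \cite{E1} and Zhu \cite{Zh} that tilting sheaves give rise to projective modules. We include a direct proof.

\subsection{Applications}

\sss{Dimensions of simple modules}
Let $W$ be the Weyl group of $G$, and let $A(u)$ be the component group of the centralizer of $u$.

\begin{theorem}[See \S\ref{ss:dim}]\label{th:intro dim}
To each simple $kG^F$-module $L$ one can attach a polynomial $f_L$, with $\dim L=f_L(q)$, having the following properties.
\begin{enumerate}
\item The polynomial $f_L$ belongs to a finite set that depends only on $W$ and the action of $F$ on it. This holds for all $p$, and also for Suzuki and Ree groups.
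\item In the setting of Theorem \ref{th:intro main}, the degree of $f_L$ is $\frac12\dim\cO_L$ and its leading coefficient is
\[
\sum_{u}\frac{\dim\Wh_u(L)}{|A(u)^F|},
\]
where $u$ runs over representatives of the $G^F$-classes in $\cO_L^F$.
\end{enumerate}
\end{theorem}

Part (1) was conjectured by Geck \cite[Conjecture 4.3]{Ge}. For unipotent modules it is close to a recent theorem of Eteve \cite{E2}, which says that only finitely many unipotent decomposition matrices occur as $q$ and $\ell$ vary. Part (2) is an analogue of the formula of M\oe glin and Waldspurger \cite{MW} for $p$-adic groups.

\sss{Extensions}
Wave front sets also restrict the $\Ext$-quiver of $kG^F$.

\begin{theorem}[See \S\ref{ss:ext}]\label{th:intro ext}
In the setting of Theorem \ref{th:intro main}, let $L$ and $L'$ be simple modules with $\Ext^1_{kG^F}(L,L')\ne0$. Then $\cO_L\subset\ov{\cO_{L'}}$ or $\cO_{L'}\subset\ov{\cO_L}$.
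\end{theorem}

\subsection{Further directions}
Theorem \ref{th:main} attaches a complex nilpotent orbit to a simple module even when $p$ is bad. We do not interpret this orbit in terms of Whittaker models. Nor do we determine which orbits occur in a given block.

\subsection{Notation and convention}

\sss{Groups}
From now on $p$ is arbitrary, and $F$ is any endomorphism of $G$ some power of which is a Frobenius map. The stronger assumptions of Theorem \ref{th:intro main} are needed only where the $\G_u$ appear. Fix an $F$-stable Borel subgroup $B=TU$ with $T$ an $F$-stable maximal torus, and let $U^-$ be the opposite unipotent subgroup. Put
\[
d=\dim G,\qquad N=\dim U,\qquad b=\dim B=d-N.
\]
For $w\in W$ we write $l(w)$ for its length, $\dot w$ for a lift to $G$, and $G_w=B\dot wB$. The longest element is $w_0$. For a simple reflection $s$, let $U_s\subset U$ and $U_{-s}\subset U^-$ be the corresponding root subgroups.

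On $X_*(T)\otimes\RR$ we have $F=q\sigma$, with $q>1$ real and $\sigma$ of finite order. Then $\sigma w\sigma^{-1}=F(w)$ for $w\in W$.

\sss{Sheaves}
We use constructible \'etale complexes with coefficients in $k$. Functors are derived, Tate twists are ignored, and $\DD$ is Verdier duality. Let a connected group $H$ act on a variety with action map $a$, and let $\cL$ be a multiplicative local system on $H$. A perverse sheaf $A$ is \emph{$(H,\cL)$-equivariant} if $a^*A\cong\cL\bt A$. This property passes to subquotients \cite[4.2.6]{BBD}. When $H$ is unipotent we use the same definition for complexes, and it is then stable under cones.

\section{Recollections on Springer theory}

In this section we work with the complex group that has the same root datum as $G$. Let $\cB$ be its flag variety and $\cN$ its nilpotent cone. All results in this section are known.

\subsection{Nilpotent support}

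\sss{Springer correspondence}\label{sss:Springer}
For $E\in\Irr(W)$, let $\cO(E)\subset\cN$ be the orbit attached to $E$ by the Springer correspondence, normalized so that $\cO(\sgn)=\{0\}$. For an orbit $\cO$, let $E_\cO$ be the representation attached to the trivial local system on $\cO$, and put $d_\cO=N-\frac12\dim\cO$.

Let $R=\bigoplus_{i=0}^NR_i$ be the coinvariant algebra of $W$. By \cite{BM}, a representation $E$ with $\cO(E)=\cO$ does not occur in $R_i$ for $i<d_\cO$. It occurs in $R_{d_\cO}$ if and only if $E=E_\cO$, and then with multiplicity one.

\begin{defn}
The \emph{nilpotent support} $\NS(x)$ of $x\in\RR W$ is the union of the closures $\ov{\cO(E)}$, taken over all $E\in\Irr(W)$ on which $x$ acts by a nonzero operator.
\end{defn}

Clearly $\NS(yx)\subset\NS(x)$ for $y\in\RR W$. Let $x\mapsto x^*$ be the linear extension of $w\mapsto w^{-1}$. Since the representations of $W$ are orthogonal, $\NS(x^*)=\NS(x)$.

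\subsection{Effective elements}

\sss{The conormal basis}\label{sss:conormal}
Send $w\in W$ to the characteristic cycle of the standard perverse sheaf on the Schubert cell of $w$. This identifies $\ZZ W$ with the free abelian group on the closures of the conormal bundles to the Schubert cells. Let $\Lambda_w\in\ZZ W$ correspond to the conormal variety indexed by $w$. Let $\ov{\cO_w}$ be the orbit closure swept out by the image of this variety under the moment map. We call $x\in\RR W$ \emph{effective} if it is a nonnegative combination of the $\Lambda_w$.

By Kashiwara and Tanisaki \cite{KT}, this identification of $\ZZ W$ with the top homology of the Steinberg variety is $W\times W$-equivariant. The structure of that homology group is described in \cite{KL} and \cite[\S\S3.4--3.5]{CG}, as follows.

Let $Y\subset\cN$ be a closed union of orbits. The $\Lambda_w$ with $\cO_w\subset Y$ span the ideal
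\[
\bigoplus_{\cO(E)\subset Y}\End(E)\subset\RR W.
\]
The subquotient corresponding to the orbit of $e\in\cN$ is $(H_e\otimes H_e)^{A(e)}$. Here $H_e$ is the top homology of the Springer fiber $\cB_e$, and $A(e)$ is the component group of the centralizer. If $e\in\cO_w$, the image of $\Lambda_w$ in this subquotient is a positive multiple of the sum over an $A(e)$-orbit of pairs of components of $\cB_e$.

\begin{lemma}\label{l:eff}
Let $x,y\in\RR W$ be effective.
\begin{enumerate}
\item We have $\NS(x+y)=\NS(x)\cup\NS(y)$.
\item If $\cO$ is an open orbit in $\NS(x)$, then $x$ acts on $E_\cO$ by a nonzero operator.
\end{enumerate}
\end{lemma}
\begin{proof}
By \S\ref{sss:conormal}, $\NS(\sum c_w\Lambda_w)$ is the union of the $\ov{\cO_w}$ with $c_w\ne0$. This gives (1). For (2), take $e\in\cO$. The image of $x$ in $H_e\otimes H_e$ is a nonzero nonnegative combination of pairs of components. Its component in $\End(E_\cO)$ is its average under $A(e)\times A(e)$, which is again nonzero.
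\end{proof}

\section{The category $\cD$}

We introduce the category of monodromic sheaves on $G$ and show that its perverse objects have effective classes in $\ZZ W$. We then construct intertwining and wall-crossing functors. These are familiar for $\ell$-adic sheaves (see for instance \cite{BY}). We give proofs that apply to modular coefficients and arbitrary monodromy.

\subsection{Definitions}

\sss{Standard objects}
A \emph{Kummer local system} on a torus is a rank one local system of finite order prime to $p$. Let $j_w:G_w\to G$ be the inclusion, which is an affine morphism. Define $t_w:G_w\to T$ by $t_w(u\dot wtu')=t$. For a Kummer local system $\cL$ on $T$, let
\[
\D(w,\cL),\qquad \nabla(w,\cL),\qquad \IC(w,\cL)
\]
be the extensions of $t_w^*\cL[\dim G_w]$ by $j_{w!}$, $j_{w*}$ and $j_{w!*}$ respectively. These perverse sheaves are $(B,\cL)$-equivariant on the right and $(B,w\cL)$-equivariant on the left. Their composition factors are therefore of the form $\IC(y,\cL)$.

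Let $\cP$ be the category of perverse sheaves on $G$ all of whose composition factors are among the $\IC(w,\cL)$. Let $\cD\subset D^b_c(G)$ consist of the complexes with perverse cohomology in $\cP$. If for each pair $(w,\cL)$ we choose one of the three objects above, we obtain a set of generators of the triangulated category $\cD$. Objects of $\cD$ are $U$-equivariant on both sides.

Let $\cA_\cL\subset\cP$ be the full subcategory of right $(B,\cL)$-equivariant objects. It is closed under subquotients, and its simple objects are the $\IC(w,\cL)$ for $w\in W$.

\sss{The class map}
For $A\in\cD$ define
\[
\cl(A)=\sum_{w\in W}(-1)^{\dim G_w}\chi(A_{\dot w})\,w\in\ZZ W,
\]
where $\chi(A_{\dot w})$ is the Euler characteristic of the stalk. Then $\cl(\D(w,\cL))=w$. In particular $\cl:K_0(\cA_\cL)\to\ZZ W$ is an isomorphism.

\subsection{Characteristic cycles}

\begin{prop}\label{p:eff}
We have $\cl(\nabla(w,\cL))=w$. For every $A\in\cP$, the element $\cl(A)$ is effective.
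\end{prop}
\begin{proof}
We reduce to characteristic zero. Lift $(G,B,T)$ and $\cL$ to the ring of Witt vectors of $\ov\FF_p$, and identify an algebraic closure of its fraction field with $\CC$. Let $\Psi$ be the functor of nearby cycles from $G_\CC$ to $G$.

For a reduced expression $w=s_1\cdots s_n$, let $P_i$ be the minimal parabolic subgroup attached to $s_i$. The scheme $P_1\times^B\cdots\times^BP_n$ is proper over $G$ and smooth over the base. It contains $G_w$ as the complement of a relative normal crossing divisor, along which $t_w^*\cL$ is tamely ramified. By \cite[XIII, 2.1.11]{SGA7} and proper base change, $\Psi(\D(w,\cL)_\CC)\cong\D(w,\cL)$. The functor $\Psi$ commutes with duality and is t-exact \cite[\S4]{Il}. Hence it sends $\nabla(w,\cL)_\CC$ to $\nabla(w,\cL)$. Taking the image of the canonical map $\D\to\nabla$, we see that it also sends $\IC(w,\cL)_\CC$ to $\IC(w,\cL)$. The expansions of $\nabla(w,\cL)$ and $\IC(w,\cL)$ in terms of standard objects can therefore be computed over $\CC$.

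Over $\CC$, the stalks of $\nabla(w,\cL)$ outside $G_w$ have Euler characteristic zero. This gives the first claim. For the second, the characteristic cycle of a perverse sheaf with coefficients in any field is effective, and it depends only on the Euler characteristics of the stalks (see \cite{VW}). The characteristic cycle of $\IC(w,\cL)_\CC$ is thus the pullback, under $G_\CC\to\cB$, of the cycle corresponding to $\cl(\IC(w,\cL))$ in \S\ref{sss:conormal}. So that cycle is effective.
\end{proof}

\sss{Filtration by nilpotent support}\label{sss:DY}
For $A\in\cP$ write $\NS(A)=\NS(\cl(A))$. Let $Y\subset\cN$ be a closed union of orbits. By Proposition \ref{p:eff} and Lemma \ref{l:eff}(1), the objects with $\NS(A)\subset Y$ form a Serre subcategory $\cP_Y\subset\cP$. Let $\cD_Y\subset\cD$ be the triangulated subcategory of complexes with perverse cohomology in $\cP_Y$.

Proposition \ref{p:eff} also gives $\cl(\DD A)=\cl(A)$. Pullback under the inversion of $G$ replaces $\cl(A)$ by $\cl(A)^*$. Hence both operations preserve $\cD_Y$.

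\subsection{Intertwining functors}

For $w\in W$, put $U_w=U\cap\dot wU^-\dot w^{-1}$ and define $a_w:U_w\times G\to G$ by $a_w(u,g)=u\dot wg$. Set
\[
I_w^!A=a_{w!}(k[l(w)]\bt A),\qquad I_w^*A=a_{w*}(k[l(w)]\bt A).
\]
Changing the lift $\dot w$ changes these functors by translation by an element of $T$. Such a translation preserves the isomorphism classes of the objects $\D$, $\nabla$ and $\IC$, and we omit it from the notation. With this convention, $I^!_{w}=I^!_{s_1}\cdots I^!_{s_n}$ for a reduced expression $w=s_1\cdots s_n$, and likewise for $I^*_w$.

Let $J^!_w$ be the conjugate of $I^!_{w^{-1}}$ by the inversion of $G$. It is defined by the map $(g,u)\mapsto g\dot wu$ on $G\times U_{w^{-1}}$.

\begin{lemma}\label{l:I}
Let $s$ be a simple reflection.
\begin{enumerate}
\item If $sw>w$, then $I_s^!\D(w,\cL)\cong\D(sw,\cL)$ and $I_s^*\nabla(w,\cL)\cong\nabla(sw,\cL)$.
\item The functors $I_s^!$ and $I_s^*$ are mutually inverse autoequivalences of $\cD$. Both act on classes as left multiplication by $s$.
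\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $a_s$ maps $U_s\times G_w$ isomorphically onto $G_{sw}$.

For (2), we first show that $I_s^!\nabla(s,\cL)\cong\D(1,\cL)$. The stalk of the left side at $g$ is $R\G_c(\dot s^{-1}U_sg,\nabla(s,\cL))[1]$. If $g\in B$, the line $\dot s^{-1}U_sg$ lies in $G_s$ and the sheaf is constant on it, so the stalk is $k[b]$. If $g\in G_s$, the line meets $B$ transversally in one point. The stalk is then a shift of $R\G_c(\mathbb{A}^1,j_*\cK)=0$, where $j:\Gm\to\mathbb{A}^1$ is the inclusion and $\cK$ is a Kummer local system. Right equivariance now gives the claim.

Next let $A$ be a perverse sheaf which is $(B,\cL)$-equivariant on the left, and put $P=B\cup G_s$. For a right $(B,\cL)$-equivariant sheaf $M$ on $P$, the sheaf $M\bt A[-b]$ descends to $P\times^BG$. Let $M\star A$ be its direct image under the proper map $P\times^BG\to G$. We have $\D(1,\cL)\star A\cong A$, and $\nabla(s,\cL)\star A\cong I_s^*A$ by the K\"unneth formula. The functor $I^!_s$ commutes with $(-)\star A$. Hence $I_s^!I_s^*A\cong A$, and dually $I_s^*I_s^!A\cong A$.

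In particular $I_s^!\nabla(w,\cL)\cong\nabla(sw,\cL)$ when $sw<w$. Together with (1) and Proposition \ref{p:eff}, this shows that $I_s^!$ preserves $\cD$ and multiplies classes by $s$. The same follows for $I^*_s$ by duality. On $U_s$-equivariant complexes $I_s^!$ is left adjoint to $I_s^*$, since both Hom spaces equal $\Hom(\dot s_*A,A'[1])$. For $A=\D(w,\cL)$, the unit and the counit are nonzero maps between objects isomorphic to $A$. Since $\End(A)=k$, they are isomorphisms. These objects generate $\cD$, which proves (2).
\end{proof}

\subsection{Wall-crossing functors}

Fix a simple reflection $s$ and a nontrivial Artin--Schreier sheaf $\cL_\psi$ on $U_{-s}\cong\mathbb{G}_a$. Let $a$ and $a^-$ denote the actions of $U_s$ and $U_{-s}$ on $G$ by left translation. For $?\in\{!,*\}$ put
\[
\Av_?A=a_?(k[1]\bt A),\qquad \Av^\psi_?A=a^-_?(\cL_\psi[1]\bt A),
\]
and define
\[
\theta_s=\Av_!\circ\Av_!^\psi,\qquad \theta'_s=\Av_*\circ\Av_*^\psi.
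\]

\begin{lemma}\label{l:theta}
\begin{enumerate}
\item For every simple $K\in\cP$ there is a distinguished triangle $I_s^!K\to\theta_sK\to K\to$.
\item The functors $\theta_s$ and $\theta_s'$ are exact endofunctors of $\cP$ and of each $\cA_\cL$. Both act on classes as left multiplication by $1+s$, and $\theta_s$ is left adjoint to $\theta'_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The complex $\theta_sK$ is the $!$-direct image of $k[1]\bt\cL_\psi[1]\bt K$ under the multiplication map $U_s\times U_{-s}\times G\to G$. The closed subset where the second coordinate is $1$ contributes $K$. On the complement, write the second coordinate as $u_1(c)\dot s\,t(c)u_2(c)$, where $c\in\Gm$, $u_i(c)\in U_s$, and $t$ is a translate of a cocharacter of $T$. Absorb $u_1(c)$ into the first coordinate and $t(c)u_2(c)$ into the third. By the left equivariance of $K$, the contribution of the complement is
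\[
I_s^!K\otimes R\G_c(\Gm,\cL_\psi\otimes\cK)[1]
\]
for some Kummer local system $\cK$. The second factor is one-dimensional and lies in degree zero.

(2) By (1) and Lemma \ref{l:I}, $\theta_s$ preserves $\cD$ and multiplies classes by $1+s$. The same follows for $\theta'_s$ by duality. Both functors preserve right equivariance. For $A,A'\in\cD$, both $\Hom(\theta_sA,A')$ and $\Hom(A,\theta_s'A')$ equal $\Hom(\Av^\psi_!A,\Av_*^\psi A')$. This is the adjunction.

It remains to prove exactness. We first observe that a perverse sheaf $Q$ which is both $U_s$-equivariant and $(U_{-s},\cL_\psi)$-equivariant is zero. Indeed, some lift of $s$ lies in $U_sU_{-s}U_s$, so $Q$ is isomorphic to its translate by this lift. Then $Q$ is also $U_{-s}$-equivariant. Thus $k\bt Q\cong\cL_\psi\bt Q$, and $Q=0$.

Now let $A$ be perverse and $U_s$-equivariant. The map $a^-$ is affine with one-dimensional fibers, so $\Av_!^\psi A$ lies in perverse degrees $0$ and $1$. Let $M$ be its perverse cohomology in degree $1$; it is $(U_{-s},\cL_\psi)$-equivariant. If $M\neq0$, adjunction turns the truncation map $\Av^\psi_!A\to M[-1]$ into a nonzero map $A\to M$. The image of this map contradicts the observation above. Hence $\Av^\psi_!A$ is perverse. The same argument, with the two groups exchanged, shows that $\Av_!\Av_!^\psi A$ is perverse. The case of $\theta'_s$ is dual.
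\end{proof}

\begin{cor}\label{c:stable}
Each $\cD_Y$ is stable under $\theta_s$, $\theta_s'$, $I_w^!$, $I^*_w$ and $J^!_w$.
\end{cor}
\begin{proof}
For $\theta_s$ and $\theta'_s$ this follows from Lemma \ref{l:theta}(2). For $I_s^!$ it then follows from Lemma \ref{l:theta}(1). The remaining cases follow by duality and inversion (\S\ref{sss:DY}).
\end{proof}

\section{Nilpotent supports of simple sheaves}

In this section we show that the nilpotent support of a simple object of $\cP$ is irreducible. The point is that the length of a sheaf obtained by wall-crossing is controlled by its head, and the head is controlled by adjunction.

\subsection{Length and head}

By a \emph{monomial} we mean a product of elements of the form $1+s$ in $\RR W$, the empty product included. The monomials span $\RR W$.

\begin{defn}
An endofunctor $\Th$ of $\cP$ is \emph{admissible} if it satisfies the following conditions.
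\begin{itemize}
\item It is a finite direct sum of composites of the $\theta_s$, and the summands include the identity functor and every $\theta_s$.
\item The element $a\in\ZZ W$ by which it acts on classes satisfies $a^*=a$ and is positive definite on $\RR W$.
\end{itemize}
For such $\Th$, let $\lambda_\cO(\Th)$ be the largest eigenvalue of $a$ on $E_\cO$.
\end{defn}

For example, $\mathrm{id}\oplus\bigoplus_s\theta_s$ is admissible. An admissible functor $\Th$ has an exact right adjoint $\Th'$, which acts on classes by $a^*=a$.

\begin{lemma}\label{l:head}
Let $\Th$ be admissible and let $M\in\cP$. There is a constant $C$ such that for all $n\geq 0$
\[
\len(\Th^nM)\le C\cdot\len(\mathrm{head}(\Th^nM)).
\]
\end{lemma}
\begin{proof}
We first show that $\cA_\cL$ has enough projectives. For $A\in\cA_\cL$, the dimension of $\Hom(\D(w_0,\cL),A)$ is the rank of $A$ on the open cell, which is the coefficient of $w_0$ in $\cl(A)$. So $\D(w_0,\cL)$ is projective. By Lemma \ref{l:theta}(2), so is $\theta_{s_1}\cdots\theta_{s_m}\D(w_0,\cL)$. The dimension of the space of maps from this object to $A$ is the coefficient of $w_0$ in $(1+s_m)\cdots(1+s_1)\cl(A)$. If $A$ is simple, this coefficient is nonzero for some monomial, because $\cl(A)\ne0$.

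Since $\cA_\cL$ has finitely many simple objects, its objects have bounded Loewy length. Applying $\Th^n$ to a composition series of $M$, we see that the Loewy length of $\Th^nM$ is bounded independently of $n$. We also see that only finitely many simple objects occur in the $\Th^nM$. Let $e$ be the sum of the dimensions of the $\Ext^1$ groups between these simple objects. The length of each radical layer of $\Th^nM$ is at most $e$ times that of the preceding layer, and the lemma follows.
\end{proof}

\subsection{Irreducibility}

\begin{theorem}\label{th:irr}
Let $K\in\cP$ be simple. Then $\NS(K)$ is the closure of a single orbit $\cO_K$. Moreover, for every admissible $\Th$, the sequence $\lambda_{\cO_K}(\Th)^{-n}\,\len(\Th^nK)$ has a finite nonzero limit.
\end{theorem}
\begin{proof}
Say $K\in\cA_\cL$. For simple objects of $\cA_\cL$, write $K_1\to K_2$ if $K_2$ is a composition factor of $\Th^nK_1$ for some $n$. Put
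\[
\Sigma=\{K'\mid K\to K'\},\qquad \Sigma_0=\{K'\in\Sigma\mid K'\to K\}.
\]
Let $X$ and $X'$ be the subspaces of $\RR W$ spanned by the classes of the objects of $\Sigma$ and of $\Sigma-\Sigma_0$ respectively. Both are stable under every $1+s$, so they are left ideals. We use the classes of the objects of $\Sigma$ as a basis of $X$.

The matrix of $a$ on $X/X'$ is nonnegative and irreducible, and its diagonal entries are positive. By the Perron--Frobenius theorem, its spectral radius $\lambda$ is a simple eigenvalue. Moreover, the image of $\lambda^{-n}a^n\cl(K)$ in $X/X'$ converges to a vector with positive coordinates. In particular, the number of composition factors of $\Th^nK$ that lie in $\Sigma_0$ is $O(\lambda^n)$.

Let $K'$ be a simple quotient of $\Th^nK$. By adjunction, $K$ embeds in $(\Th')^nK'$. This object has the same class as $\Th^nK'$, hence the same composition factors. So $K'\in\Sigma_0$. By Lemma \ref{l:head}, the total length of $\Th^nK$ is therefore $O(\lambda^n)$. Since $a$ is diagonalizable with positive eigenvalues, the bounded sequence $\lambda^{-n}a^n\cl(K)$ converges. Let $v\in X$ be its limit. Then $av=\lambda v$, the coordinates of $v$ are nonnegative, and those indexed by $\Sigma_0$ are positive.

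We claim that all eigenvalues of $a$ on $X'$ are smaller than $\lambda$. Write $v=v_0+v'$, with $v_0$ supported on $\Sigma_0$ and $v'\in X'$. Because the identity is a summand of $\Th$, every object of $\Sigma$ occurs in $\Th^mK$ for $m$ large. For such $m$, all coordinates of $a^mv_0$ are positive. Now compare the coordinates indexed by $\Sigma-\Sigma_0$ in the equation $\lambda^mv=a^mv_0+a^mv'$. We find that $v'$ has positive coordinates in $X'$, and that $a^mv'<\lambda^mv'$ in each of these coordinates. This proves the claim.

Thus $\lambda$ is the largest eigenvalue of $a$ on $X$, and it has multiplicity one. If we decompose $X$ into minimal left ideals, $v$ must lie in one of them. Let $E\in\Irr(W)$ be the isomorphism class of this ideal. Then $v$ lies in the factor $\End(E)$ of $\RR W$, so $\NS(v)=\ov{\cO(E)}$.

Since $v\in\RR W\cdot\cl(K)$, we have $\NS(v)\subset\NS(K)$. On the other hand, $v$ is the sum of a positive multiple of $\cl(K)$ and an effective element. So $\NS(K)\subset\NS(v)$ by Lemma \ref{l:eff}(1). This proves the first assertion, with $\cO_K=\cO(E)$. By Lemma \ref{l:eff}(2) we have $E=E_{\cO_K}$. Hence $\lambda=\lambda_{\cO_K}(\Th)$, which gives the second assertion.
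\end{proof}

\subsection{Objects with simple head}

The next proposition is used only in \S\ref{ss:ext}.

\begin{prop}\label{p:simple head}
Let $M\in\cP$ have simple head $K$. If $\cO_K$ is open in $\NS(M)$, then $\NS(M)=\ov{\cO_K}$.
\end{prop}
\begin{proof}
Put $\cO=\cO_K$, and suppose that $\NS(M)$ has a second open orbit $\cO'$. Then $\cO'=\cO_{K'}$ for some composition factor $K'$ of $M$. Replacing $M$ by a quotient, we may assume that its socle is $K'$.

Let $\Th$ be admissible, and let $K''$ be a simple quotient of $\Th^nM$. There is a nonzero map $M\to(\Th')^nK''$. So $K$ occurs in $(\Th')^nK''$, and $\cO\subset\NS(K'')$. If $K''$ occurs in $\Th^nK_1$ for a composition factor $K_1$ of $M$, it follows that $\cO\subset\NS(K_1)$. Since $\cO$ is open in $\NS(M)$, this forces $\cO_{K_1}=\cO$. By Theorem \ref{th:irr}, the head of $\Th^nM$ therefore has length $O(\lambda_\cO(\Th)^n)$. By Lemma \ref{l:head}, the same bound holds for $\Th^nM$, and hence for its subobject $\Th^nK'$. We conclude that $\lambda_{\cO'}(\Th)\le\lambda_\cO(\Th)$. The same argument for $\DD M$ gives the opposite inequality. Thus
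\begin{equation}\label{eq:lambda}
\lambda_\cO(\Th)=\lambda_{\cO'}(\Th)\quad\text{for all admissible }\Th.
\end{equation}

Choose finitely many monomials $x_i$, including $1$ and all the $1+s$, such that the elements $x_i+x_i^*$ span the space $S=\{x\in\RR W\mid x^*=x\}$. The positive definite elements of the form $\sum c_i(x_i+x_i^*)$ with all $c_i>0$ form a nonempty open subset $\Omega\subset S$. Those with rational $c_i$ are dense in $\Omega$, and each of them is proportional to the class of an admissible functor. By \eqref{eq:lambda} and continuity, every element of $\Omega$ has the same largest eigenvalue on $E_\cO$ as on $E_{\cO'}$. This is impossible, because adding a small multiple of the central idempotent of $E_\cO$ changes the first eigenvalue and not the second.
\end{proof}

\section{The horocycle transform}

We construct an exact functor from $kG^F$-modules to $\cP$ and compute the classes of its values. We then show that its left adjoint does not increase nilpotent supports. One vanishing statement is postponed to Appendix \ref{app}.

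\subsection{The Lang map}

\sss{Deligne--Lusztig varieties}\label{sss:DL}
The Lang map $\wp:G\to G$, $g\mapsto g^{-1}F(g)$, is a $G^F$-torsor. Let $\rho:G\to\mathrm{pt}/G^F$ be its classifying map. Equivalently, $\rho$ is the quotient map for the action $h\cdot g=hgF(h)^{-1}$ of $G$ on itself. It is smooth of relative dimension $d$. We identify $D^b_c(\mathrm{pt}/G^F)$ with the bounded derived category of finite-dimensional $kG^F$-modules. Then $\rho_!A=R\G_c(G,\wp^*A)$.

Let $\pi:G\to G/B$ be the projection. We have $\wp^{-1}(G_w)=\pi^{-1}(X(w))$, where $X(w)$ is the Deligne--Lusztig variety. It is smooth of dimension $l(w)$. The variety $\wp^{-1}(\dot wU)$ is a torsor over $X(w)$ under $(U\cap\dot wU\dot w^{-1})\rtimes T^{wF}$. Its quotient by the unipotent factor is a $T^{wF}$-torsor $Y(\dot w)\to X(w)$; see \cite[\S1]{DL}. Each character $T^{wF}\to k^\times$ thus defines a local system on $X(w)$, which we call a \emph{Deligne--Lusztig local system}.

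\begin{prop}[See Appendix \ref{app}]\label{p:van}
If $\cF$ is a Deligne--Lusztig local system on $X(w)$, then $H^i(X(w),\cF)=0$ for $i>l(w)$. Consequently $H^i(Y(\dot w),k)=0$ for $i>l(w)$.
\end{prop}

\sss{Pullbacks of standard objects}\label{sss:pullback}
Let $\cL'$ be the pullback of $\cL$ under the isogeny $t\mapsto\dot w^{-1}t^{-1}\dot wF(t)$ of $T$, whose kernel is $T^{wF}$. The sheaves $\wp^*\D(w,\cL)$ and $\wp^*\nabla(w,\cL)$ are right $(B,\cL')$-equivariant. If $\cL'$ is nontrivial, both are killed by $\pi_!$. If $\cL'$ is trivial, then $\cL$ corresponds to a character of $T^{wF}$, and
\[
\wp^*\D(w,\cL)\cong\pi^*j_!\cF[l(w)+b],\qquad \wp^*\nabla(w,\cL)\cong\pi^*j_*\cF[l(w)+b].
\]
Here $j:X(w)\to G/B$ is the inclusion and $\cF$ is a Deligne--Lusztig local system. Every such $\cF$ arises in this way. The sheaves $R^i\pi_!k$ are constant, and they are nonzero exactly for $d\le i\le2b$. Proposition \ref{p:van} therefore gives
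\begin{equation}\label{eq:nabla}
\rho_!\nabla(w,\cL)\in D^{\le b}\quad\text{for all }w\text{ and }\cL.
\end{equation}

\subsection{The class of a module}

Let $Q_w$ be the Green function of a maximal torus of type $w$, extended by zero to $G^F$. For a $kG^F$-module $V$ with Brauer character $\varphi_V$, put
\[
a_w(V)=|T^{wF}|\,\langle\varphi_V,Q_w\rangle,\qquad z(V)=\sum_{w\in W}\sgn(w)\,a_w(V)\,w.
\]
These quantities are additive in $V$.

The complex $R\G_c(\wp^{-1}(\dot wU),\ZZ_\ell)$ is a perfect complex of $\ZZ_\ell G^F$-modules. Its character is the sum $\sum_\theta R_w^\theta$ of the Deligne--Lusztig characters of type $w$, which equals $|T^{wF}|Q_w$ \cite[3.5, 4.2]{DL}. Tensoring with $V$, we obtain
\begin{equation}\label{eq:aw}
a_w(V)=\chi(R\G_c(\dot wU,\rho^*V))\in\ZZ.
\end{equation}
As $Q_w$ is real, it follows that $z(V^*)=z(V)$.

The regular character of $G^F$ is $|W|^{-1}\sum_wQ_w(1)|T^{wF}|Q_w$ by \cite[7.5]{DL}. By \cite[7.1]{DL} and Molien's formula, $Q_w(1)=\sgn(w)\sum_iq^{N-i}\Tr(w\sigma,R_i)$. Hence $\dim V=f_V(q)$, where
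\begin{equation}\label{eq:dim}
f_V(t)=\frac1{|W|}\sum_{i=0}^N\Tr(z(V)\sigma,R_i)\,t^{N-i}.
\end{equation}
In particular $z(V)\ne0$ when $V\neq0$. We write $\NS(V)=\NS(z(V))$.

\subsection{Exactness}

Let $m:G\times U\to G$ be the multiplication map. For a bounded complex $V$ of $kG^F$-modules and $?\in\{!,*\}$, define
\[
h_?V=m_?(\rho^*V\bt k)[d+N].
\]
This complex is equivariant under right translation by $U$ and under $F$-conjugation by $B$. Its cohomology sheaves on $G_w$ are therefore pullbacks under $t_w$ of local systems given by $kT^{wF}$-modules. So $h_?V\in\cD$. Put
\[
H=I^!_{w_0}\circ h_*,\qquad H'=I_{w_0}^*\circ h_!.
\]
Then $H'(V)\cong\DD H(V^*)$. For $A\in\cD$, right $U$-equivariance and the equality $\rho^!=\rho^*[2d]$ give
\begin{equation}\label{eq:adj}
\Hom(A,h_*V)=\Hom(A,\rho^*V[d+N])=\Hom(\rho_!A[b],V).
\end{equation}
By Lemma \ref{l:I}, the functor $H$ thus has the left adjoint $H^L=\rho_!\circ I^*_{w_0}[b]$.

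\begin{theorem}\label{th:exact}
The functors $H$ and $H'$ are t-exact. For a $kG^F$-module $V$ we have $\cl(H(V))=\cl(H'(V))=w_0z(V)$.
\end{theorem}
\begin{proof}
The stalk of $h_!V$ at $\dot w$ is $R\G_c(\dot wU,\rho^*V)[d+N]$, and $\dim G_w=d-N+l(w)$. So $\cl(h_!V)=z(V)$ by \eqref{eq:aw}. The formula for the classes follows from Lemma \ref{l:I}(2) and duality. By duality again, it remains to show that $H(V)$ is perverse for every module $V$.

We first show that $H(V)\in{}^pD^{\ge0}$. Let $y\in W$. The factorization $w_0=y\cdot(w_0y)^{-1}$ is length-additive, so Lemma \ref{l:I} gives $\D(y,\cL)\cong I^!_{w_0}\nabla(w_0y,\cL)$. By \eqref{eq:adj},
\[
\Hom(\D(y,\cL),H(V)[n])=\Hom(\rho_!\nabla(w_0y,\cL)[b],V[n]).
\]
This vanishes for $n<0$ by \eqref{eq:nabla}. Since every simple object of $\cP$ is a quotient of some $\D(y,\cL)$, we get $H(V)\in{}^pD^{\ge0}$.

We now show that $H(V)\in{}^pD^{\le0}$. Let $i$ be the inclusion of the point $\dot w$ in $G$. We claim that for $A\in\cD$ there is a natural isomorphism
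\begin{equation}\label{eq:contr}
R\G_c(U^-\dot w,A)\cong i^!A[2b].
\end{equation}
Let $C$ be the costalk at $\dot w$ of the restriction $A|_{U^-\dot w}$. There are natural maps from $C$ to both sides of \eqref{eq:contr}, and it suffices to show that they are isomorphisms when $A$ is simple. The map $C\to i^!A[2b]$ is an isomorphism because $U^-\dot w$ is a transversal slice of codimension $b$ to the left action of $B$. For the other map, choose a cocharacter $\nu$ of $T$ such that conjugation by $\nu$ contracts $U^-$ to the identity. After replacing $\nu$ by a multiple, $A|_{U^-\dot w}$ is equivariant for the action $u\dot w\mapsto\nu(c)u\nu(c)^{-1}\dot w$ of $\Gm$. So $C\to R\G_c(U^-\dot w,A)$ is an isomorphism by the contraction principle \cite[Lemma 6]{Br}.

The stalk of $I^!_{w_0}A$ at $\dot w_0\dot w$ is $R\G_c(U^-\dot w,A)[N]$. By base change, $i^!h_*V=R\G(\dot wU,\rho^*V)[N-d]$. Combining these formulas with \eqref{eq:contr}, we get
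\[
H(V)_{\dot w_0\dot w}\cong R\G(\dot wU,\rho^*V)[d].
\]
Since $\dim G_{w_0w}=d-l(w)$, we have to show that $H^i(\dot wU,\rho^*V)=0$ for $i>l(w)$. For $V=kG^F$ this group is $H^i(Y(\dot w),k)$, which vanishes by Proposition \ref{p:van}. In general, write $V$ as the quotient of a free module by a submodule $V'$. For $i>l(w)$, the group $H^i(\dot wU,\rho^*V)$ embeds in $H^{i+1}(\dot wU,\rho^*V')$. These groups vanish for all modules when $i>2N$, so we conclude by descending induction on $i$.
\end{proof}

\begin{cor}\label{c:eff}
For every $kG^F$-module $V$, the element $w_0z(V)$ is effective, and $\NS(V)=\NS(H(V))=\NS(H'(V))$. The set $\NS(V)$ is the union of the sets $\NS(L)$ over the composition factors $L$ of $V$.
\end{cor}
\begin{proof}
Combine Theorem \ref{th:exact}, Proposition \ref{p:eff} and Lemma \ref{l:eff}(1).
\end{proof}

\subsection{The left adjoint}

The following argument is the Frobenius-twisted form of a standard one for character sheaves (compare \cite{MV}).

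\begin{lemma}\label{l:Mackey}
The functor $h_!\circ\rho_!$ preserves each $\cD_Y$.
\end{lemma}
\begin{proof}
It suffices to apply the functor to a simple object $A\in\cP_Y$. By base change, $h_!\rho_!A$ is a shift of the $!$-direct image of $k\bt A\bt k$ under the map
\[
G\times G\times U\to G,\qquad(g,x,u)\mapsto gxF(g)^{-1}u.
\]
Stratify the first factor by Bruhat cells. On $G_w$ write $g=u_1\dot wtu_2$, with $u_1\in U_w$, $t\in T$ and $u_2\in U$. Substitute $x'=tu_2xF(tu_2)^{-1}$ and $u'=F(u_1)^{-1}u$, and put $v=F(w)^{-1}$ and $\dot v=F(\dot w)^{-1}$. The map becomes $u_1\dot w\,x'\,\dot v\,u'$.

By the equivariance of $A$, the sheaf becomes the external product of $A$, in the variable $x'$, with a Kummer local system in the variable $t$. Integrating over $t$ and $u_2$ therefore gives a direct sum of shifts of $A$. Next write $U=(U\cap\dot v^{-1}U\dot v)\,U_{v^{-1}}$. The first factor contributes only a shift, because $A$ is right $U$-equivariant. The contribution of $G_w$ is thus a direct sum of shifts of $I^!_wJ_v^!A$. It lies in $\cD_Y$ by Corollary \ref{c:stable}.
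\end{proof}

\begin{prop}\label{p:VM}
For every $M\in\cP$ there is a $kG^F$-module $V_M$ with $\NS(V_M)\subset\NS(M)$ such that
\[
\Hom(V_M,V)=\Hom(M,H(V))
\]
functorially in the module $V$.
\end{prop}
\begin{proof}
Since $H$ is t-exact, $H^L(M)$ lies in degrees $\le0$. Its cohomology $V_M$ in degree zero represents the stated functor. Put $Y=\NS(M)$. By Lemma \ref{l:Mackey} and Corollary \ref{c:stable},
\[
H'H^L(M)=I^*_{w_0}\,h_!\,\rho_!\,I^*_{w_0}M[b]\in\cD_Y.
\]
Since $H'$ is t-exact, $H'(V_M)$ is a perverse cohomology sheaf of this complex. Hence $\NS(V_M)=\NS(H'(V_M))\subset Y$.
\end{proof}

\section{The wave front set}

We prove Theorem \ref{th:intro main} and deduce its applications.

\subsection{Simple modules}

\begin{theorem}\label{th:main}
Let $L$ be a simple $kG^F$-module. Then $\NS(L)$ is the closure of a single orbit $\cO_L$. Moreover, $\cO_L=\cO_K$ for every simple subobject $K$ of $H(L)$.
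\end{theorem}
\begin{proof}
Since $z(L)\ne0$, the perverse sheaf $H(L)$ is nonzero. Let $K$ be a simple subobject of it. By Proposition \ref{p:VM}, the inclusion $K\to H(L)$ corresponds to a nonzero map $V_K\to L$. This map is surjective because $L$ is simple. Using Corollary \ref{c:eff}, we get
\[
\NS(L)\subset\NS(V_K)\subset\NS(K)\subset\NS(H(L))=\NS(L).
\]
So $\NS(L)=\NS(K)$, and Theorem \ref{th:irr} applies.
\end{proof}

\subsection{Comparison with generalized Whittaker models}

In this subsection $p$ is good and $F$ is a Frobenius map. We identify the unipotent classes of $G$ with the orbits in $\cN$ in the usual way. This identification preserves dimensions, closure relations and the Springer correspondence. A class $\cO$ is $F$-stable if and only if $E_\cO$ is $\sigma$-stable.

\sss{Lusztig's formula}
Let $\gamma_u$ be the ordinary character of the projective module $\G_u$, so that $\dim\Wh_u(V)=\langle\varphi_V,\gamma_u\rangle$. For an $F$-stable class $\cO$ put
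\[
\gamma_\cO=\sum_u|A(u)^F|^{-1}\gamma_u,
\]
where $u$ runs over representatives of the $G^F$-classes in $\cO^F$. Extend each $\sigma$-stable $E\in\Irr(W)$ to a real representation of $W\rtimes\langle\sigma\rangle$. For $E=E_\cO$ take the extension that occurs in $R_{d_\cO}$. Put
\[
\widetilde Q_E=\frac1{|W|}\sum_{w\in W}\sgn(w)\Tr(w\sigma,E)\,|T^{wF}|\,Q_w.
\]
The only result on the $\gamma_u$ that we use is the following: there are scalars $c_{\cO,E}$ such that
\begin{equation}\label{eq:GG}
\gamma_\cO=\widetilde Q_{E_\cO}+\sum_{E}c_{\cO,E}\,\widetilde Q_E,
\end{equation}
where $E$ runs over the $\sigma$-stable representations with $\cO\subset\ov{\cO(E)}$ and $\cO\neq\cO(E)$.

This is Lusztig's formula \cite[\S7]{Lu} for the combination of the $\gamma_u$ attached to the trivial local system on $\cO$. Up to signs and powers of $q$, its coefficients are entries of the block unitriangular matrix of the Lusztig--Shoji algorithm, evaluated at $q^{-1}$. Taylor \cite[\S11]{Ta} proves the formula for acceptable primes, which include all very good primes, and all primes for $\mathrm{GL}_n$. The case of a good prime reduces to these two. Indeed, after division by $|G^F|$, both sides of \eqref{eq:GG} are functions on the set of unipotent elements that depend only on the adjoint group, and both are compatible with products and with restriction of scalars.

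\begin{prop}\label{p:WF}
For every $kG^F$-module $V$ we have $\WF(V)=\NS(V)$. Every open orbit $\cO$ of this set is $F$-stable, and
\begin{equation}\label{eq:mult}
\langle\varphi_V,\gamma_\cO\rangle=\frac1{|W|}\Tr(z(V)\sigma,E_\cO)\neq0.
\end{equation}
\end{prop}
\begin{proof}
Put $z=z(V)$. The integer $a_w(V)$ depends only on the $F$-conjugacy class of $w$, so $xz=zF(x)$ for all $x\in W$. By Schur's lemma, $z$ acts by zero on $E$ unless $E$ is $\sigma$-stable, and in that case $z\sigma$ acts on $E$ by a scalar. For $\sigma$-stable $E$, the number
\[
\langle\varphi_V,\widetilde Q_E\rangle=|W|^{-1}\Tr(z\sigma,E)
\]
is therefore nonzero exactly when $z$ acts on $E$ by a nonzero operator.

Let $\cO$ be an $F$-stable class not contained in $\NS(V)$. Every term on the right side of \eqref{eq:GG} is orthogonal to $\varphi_V$. Since $\langle\varphi_V,\gamma_\cO\rangle$ is a combination of the numbers $\dim\Wh_u(V)$ with positive coefficients, $\Wh_u(V)=0$ for all $u\in\cO^F$. Hence $\WF(V)\subset\NS(V)$.

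Now let $\cO$ be open in $\NS(V)$. Apply Lemma \ref{l:eff}(2) to the effective element $w_0z$. It shows that $z$ acts on $E_\cO$ by a nonzero operator. So $\cO$ is $F$-stable, and the first term on the right side of \eqref{eq:GG} is the only one that pairs nontrivially with $\varphi_V$. This gives \eqref{eq:mult}. In particular $\Wh_u(V)\ne0$ for some $u\in\cO^F$, so $\NS(V)\subset\WF(V)$.
\end{proof}

Theorem \ref{th:intro main} follows from Theorem \ref{th:main} and Proposition \ref{p:WF}.

\subsection{Proof of Theorem \ref{th:intro dim}}\label{ss:dim}

We take for $f_L$ the polynomial \eqref{eq:dim}.

(1) Choose an irreducible complex character $\chi$ of $G^F$ such that $L$ occurs in a reduction $V$ of $\chi$ modulo $\ell$. The orthogonality relations \cite[6.8]{DL} and Bessel's inequality give $\sum_\theta\langle\chi,R_w^\theta\rangle^2\le|W|$ for each $w$. Hence $a_w(V)=\sum_\theta\langle\chi,R_w^\theta\rangle$ has absolute value at most $|W|$. So the coordinates of $w_0z(V)$ in the basis $\{\Lambda_w\}$ are bounded in terms of the root system.

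By Corollary \ref{c:eff}, both $w_0z(L)$ and $w_0z(V)-w_0z(L)$ are effective elements of $\ZZ W$. This leaves finitely many possibilities for $z(L)$, and hence for $f_L$. Since only finitely many root systems have a given Weyl group, (1) follows.

(2) Put $\cO=\cO_L$. Only representations $E$ with $\cO(E)\subset\ov\cO$ contribute to the traces in \eqref{eq:dim}. By \S\ref{sss:Springer}, none of them occurs in $R_i$ for $i<d_\cO$. The only one that occurs in $R_{d_\cO}$ is $E_\cO$, and it occurs once. The leading term of $f_L$ is therefore
\[
|W|^{-1}\Tr(z(L)\sigma,E_\cO)\,t^{N-d_\cO}.
\]
Now use \eqref{eq:mult} and the equality $N-d_\cO=\frac12\dim\cO$. \qed

\subsection{Consequences for extensions}\label{ss:ext}

\begin{theorem}\label{th:head}
Let $V$ be a $kG^F$-module with simple head $L$. If $\cO_L$ is open in $\NS(V)$, then $\NS(V)=\ov{\cO_L}$.
\end{theorem}
\begin{proof}
Let $K$ be a simple subobject of $H(L)$, so that $\cO_K=\cO_L$ by Theorem \ref{th:main}. The map $H(V)\to H(L)$ is surjective. Choose a minimal subobject $M\subset H(V)$ whose image is $K$. Then $M$ has simple head $K$, and $\NS(M)\subset\NS(V)$. By Proposition \ref{p:simple head}, $\NS(M)=\ov{\cO_L}$.

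The inclusion $M\to H(V)$ corresponds to a map $V_M\to V$ whose composite with $V\to L$ is nonzero. Since $L$ is the head of $V$, this map is surjective. Hence $\NS(V)\subset\NS(V_M)\subset\NS(M)=\ov{\cO_L}$.
\end{proof}

\sss{Proof of Theorem \ref{th:intro ext}}
A nonsplit extension $V$ of $L$ by $L'$ has simple head $L$, and $\NS(V)=\ov{\cO_L}\cup\ov{\cO_{L'}}$. If $\cO_L\not\subset\ov{\cO_{L'}}$, then $\cO_L$ is open in $\NS(V)$. Theorem \ref{th:head} then gives $\cO_{L'}\subset\ov{\cO_L}$. \qed

\appendix

\section{Cohomology of Deligne--Lusztig varieties}\label{app}

In this appendix we prove Proposition \ref{p:van}. When $X(w)$ is affine, it is Artin's vanishing theorem. We reduce to that case by the method of Deligne and Lusztig \cite[1.6]{DL}. The result is not new; it is implicit in \cite{E1,Zh}.

\subsection{Elements of minimal length}\label{ss:min}

We use two known facts.
\begin{enumerate}
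\item Every $w\in W$ can be transformed into an element of minimal length in its $F$-conjugacy class by a sequence of moves $x\mapsto sxF(s)$, with $s$ simple, none of which increases the length \cite{GKP,HN}.
\item If $w$ has minimal length in its $F$-conjugacy class, then $X(w)$ is affine \cite{BR,He}.
\end{enumerate}

\begin{lemma}\label{l:cyc}
\begin{enumerate}
\item For $A\in\cD$ we have $\rho_!I_s^!A\cong\rho_!J^!_{F(s)}A$.
\item If $sx<x$, then $I^!_s\D(x,\cL)$ is a successive extension of objects $\D(y,\cL')[-i]$ with $y\in\{x,sx\}$ and $i\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $\rho$ is invariant under $F$-conjugation. For $u\in U_s$ we thus have
\[
\rho(u\dot sg)\cong\rho(gF(u)F(\dot s)),\qquad \rho(gF(\dot s)F(u))\cong\rho(ugF(\dot s)).
\]
The map $F:U_s\to U_{F(s)}$ is a universal homeomorphism, and $A$ is $U$-equivariant on both sides. Hence both sides of (1) are isomorphic to $\rho_!A'[-1]$, where $A'$ is the right translate of $A$ by $F(\dot s)$.

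(2) The stalk at $g$ is $R\G_c(\dot s^{-1}U_sg\cap G_x,t_x^*\cL)[\dim G_x+1]$. The intersection is an affine line if $g\in G_{sx}$, a line with one point removed if $g\in G_x$, and empty otherwise. In the first case the stalk lies in degree $-\dim G_{sx}$. In the second it lies in degrees $\ge-\dim G_x$.
\end{proof}

\subsection{Proof of Proposition \ref{p:van}}

By Poincar\'e duality, we must show that $H^i_c(X(w),\cF)=0$ for all $i<l(w)$ and all Deligne--Lusztig local systems $\cF$. By \S\ref{sss:pullback}, this is equivalent to the statement
\begin{equation}\label{eq:Vw}
\rho_!\D(w,\cL)\in D^{\ge N}\quad\text{for all }\cL.
\end{equation}
By \S\ref{ss:min}(2) and Artin's theorem, \eqref{eq:Vw} holds when $w$ has minimal length in its $F$-conjugacy class. In general we use induction on $l(w)$, and then on the number of moves in \S\ref{ss:min}(1). Let $w'=swF(s)\ne w$ be the result of the first move.

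Suppose that $l(w')=l(w)$. Then $\{w,w'\}=\{sx,xF(s)\}$ for some $x$ of length $l(w)-1$. By Lemma \ref{l:cyc}(1), together with Lemma \ref{l:I}(1) and its analogue for $J^!$, the statements \eqref{eq:Vw} for $w$ and for $w'$ are equivalent.

Suppose instead that $l(w')=l(w)-2$, and put $x=wF(s)$. Then $x<w$ and $sx<x$. We have $\D(w,\cL)\cong J^!_{F(s)}\D(x,\cL')$ for some $\cL'$. So $\rho_!\D(w,\cL)\cong\rho_!I^!_s\D(x,\cL')$ by Lemma \ref{l:cyc}(1). This complex lies in $D^{\geq N}$ by Lemma \ref{l:cyc}(2) and the induction hypothesis for $x$ and $sx$.

Finally, the direct image of $k$ under $Y(\dot w)\to X(w)$ is a successive extension of Deligne--Lusztig local systems. This gives the assertion about $Y(\dot w)$. \qed

\begin{thebibliography}{99}

\bibitem{AA}
P. Achar, A.-M. Aubert,
Supports unipotents de faisceaux caract\`eres.
J. Inst. Math. Jussieu 6 (2007), 173--207.

\bibitem{BBD}
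A. Beilinson, J. Bernstein, P. Deligne,
Faisceaux pervers.
Ast\'erisque 100 (1982).

\bibitem{BFO}
R. Bezrukavnikov, M. Finkelberg, V. Ostrik,
Character $D$-modules via Drinfeld center of Harish-Chandra bimodules.
Invent. Math. 188 (2012), 589--620.

\bibitem{BY}
R. Bezrukavnikov, Z. Yun,
On Koszul duality for Kac--Moody groups.
Represent. Theory 17 (2013), 1--98.

\bibitem{BR}
C. Bonnaf\'e, R. Rouquier,
Affineness of Deligne--Lusztig varieties for minimal length elements.
J. Algebra 320 (2008), 1200--1206.

\bibitem{BB}
W. Borho, J.-L. Brylinski,
Differential operators on homogeneous spaces III.
Invent. Math. 80 (1985), 1--68.

\bibitem{BM}
W. Borho, R. MacPherson,
Repr\'esentations des groupes de Weyl et homologie d'intersection pour les vari\'et\'es nilpotentes.
C. R. Acad. Sci. Paris S\'er. I 292 (1981), 707--710.

\bibitem{Br}
T. Braden,
Hyperbolic localization of intersection cohomology.
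Transform. Groups 8 (2003), 209--216.

\bibitem{BDT}
O. Brunat, O. Dudas, J. Taylor,
Unitriangular shape of decomposition matrices of unipotent blocks.
Ann. of Math. 192 (2020), 583--663.

\bibitem{Ch}
R. Chaneb,
Basic sets for unipotent blocks of finite reductive groups in bad characteristic.
arXiv:1807.11325.

\bibitem{CY}
T.-H. Chen, A. Yom Din,
A formula for the geometric Jacquet functor and its character sheaf analogue.
Geom. Funct. Anal. 27 (2017), 772--797.

\bibitem{CG}
N. Chriss, V. Ginzburg,
{\em Representation theory and complex geometry}.
Birkh\"auser, 1997.

\bibitem{SGA7}
P. Deligne, N. Katz,
{\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}.
Lecture Notes in Math. 340, Springer, 1973.

\bibitem{DL}
P. Deligne, G. Lusztig,
Representations of reductive groups over finite fields.
Ann. of Math. 103 (1976), 103--161.

\bibitem{DM}
O. Dudas, G. Malle,
Bounding Harish-Chandra series.
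arXiv:1701.01260.

\bibitem{E1}
A. Eteve,
Tilting representations of finite groups of Lie type.
arXiv:2412.13326.

\bibitem{E2}
A. Eteve,
Generic unipotent representations of finite reductive groups.
arXiv:2611.16014.

\bibitem{Ge}
M. Geck,
Remarks on modular representations of finite groups of Lie type in non-defining characteristic.
arXiv:1107.0296.

\bibitem{GKP}
M. Geck, S. Kim, G. Pfeiffer,
Minimal length elements in twisted conjugacy classes of finite Coxeter groups.
J. Algebra 229 (2000), 570--600.

\bibitem{He}
X. He,
On the affineness of Deligne--Lusztig varieties.
J. Algebra 320 (2008), 1207--1219.

\bibitem{HN}
X. He, S. Nie,
Minimal length elements of finite Coxeter groups.
Duke Math. J. 161 (2012), 2945--2967.

\bibitem{Il}
L. Illusie,
Autour du th\'eor\`eme de monodromie locale.
Ast\'erisque 223 (1994), 9--57.

\bibitem{Je}
L. T. Jensen,
Cellularity of the $p$-canonical basis for symmetric groups.
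arXiv:2009.11715.

\bibitem{Jo}
A. Joseph,
On the associated variety of a primitive ideal.
J. Algebra 93 (1985), 509--523.

\bibitem{KT}
M. Kashiwara, T. Tanisaki,
The characteristic cycles of holonomic systems on a flag manifold related to the Weyl group algebra.
Invent. Math. 77 (1984), 185--198.

\bibitem{Ka}
N. Kawanaka,
Generalized Gelfand--Graev representations and Ennola duality.
In {\em Algebraic groups and related topics}, Adv. Stud. Pure Math. 6 (1985), 175--206.

\bibitem{KL}
D. Kazhdan, G. Lusztig,
A topological approach to Springer's representations.
Adv. Math. 38 (1980), 222--228.

\bibitem{KM}
T. Kildetoft, V. Mazorchuk,
Special modules over positively based algebras.
Doc. Math. 21 (2016), 1171--1192.

\bibitem{Lu}
G. Lusztig,
A unipotent support for irreducible representations.
Adv. Math. 94 (1992), 139--179.

\bibitem{Lu2}
G. Lusztig,
Special representations of Weyl groups: a positivity property.
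Adv. Math. 327 (2018), 161--172.

\bibitem{MV}
I. Mirkovi\'c, K. Vilonen,
Characteristic varieties of character sheaves.
Invent. Math. 93 (1988), 405--418.

\bibitem{MW}
C. M\oe glin, J.-L. Waldspurger,
Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques.
Math. Z. 196 (1987), 427--452.

\bibitem{SV}
W. Schmid, K. Vilonen,
Characteristic cycles and wave front cycles of representations of reductive Lie groups.
Ann. of Math. 151 (2000), 1071--1118.

\bibitem{Ta}
J. Taylor,
Generalized Gelfand--Graev representations in small characteristics.
Nagoya Math. J. 224 (2016), 93--167.

\bibitem{Ts}
C.-C. Tsai,
Geometric wave-front set may not be a singleton.
J. Amer. Math. Soc. 37 (2024), 281--304.

\bibitem{VW}
K. Vilonen, G. Williamson,
Characteristic cycles and decomposition numbers.
Math. Res. Lett. 20 (2013), 359--366.

\bibitem{Zh}
X. Zhu,
Tame categorical local Langlands correspondence.
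arXiv:2504.07482.

\end{thebibliography}

\end{document}
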